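\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{enumitem}\setlist[enumerate]{nosep,label=\textnormal{(\arabic*)}}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{conv}[thm]{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\inv}{^{-1}}
\let\H\relax
\DeclareMathOperator{\H}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title[Semistability of solvable groups]{Novikov homology, horoballs, and semistability of solvable groups}
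\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented elementary amenable group is semistable at infinity. In particular, this holds for all finitely presented solvable groups, which answers a question of Mihalik. We also show that $\H^2(G;\Z[G])$ is free Abelian for every elementary amenable group $G$ of type $\FP_2$. Both results extend to groups without non-Abelian free subgroups that have an elementary amenable quotient which is not virtually cyclic. In the fibred case we use an exact sequence of Fisher, which controls homology at infinity when Novikov homology vanishes in both directions of a character. A solvable group may supply only one direction. We make up for the other by realising the character as a Busemann function on hyperbolic $3$-space.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely presented group with Cayley $2$-complex $X$. The group $G$ is \emph{semistable at infinity} if any two proper rays in $X$ that determine the same end are properly homotopic. For a one-ended group, this is the condition that makes the fundamental group at infinity independent of the base ray. It has been asked since the early 1980s whether every finitely presented group is semistable at infinity. Geoghegan and Mihalik \cite{GM85} showed that semistability forces $\H^2(G;\Z[G])$ to be free Abelian, and no finitely presented group is known to fail even this weaker property. We refer to \cite[Chapter 16]{Geo08} and \cite{Mih25} for background.

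Semistability is known for hyperbolic groups \cite{BM91,Swa96}, one-relator groups \cite{MT92}, and cocompactly cubulated groups \cite{She22}, among others. One of the first general results is the following.

\begin{thm}[Mihalik, \cite{Mih83}]\label{thm:Mihalik}
If a finitely presented group has an infinite, finitely generated, normal subgroup of infinite index, then it is semistable at infinity.
\end{thm}

Solvable groups have long been a test case. By a theorem of Bieri and Strebel \cite{BS78}, an infinite finitely presented solvable group is virtually an ascending HNN extension of a finitely generated group, and such extensions have been singled out as a likely source of counterexamples \cite{GGM20,Mih17}. They are known to be semistable when the base is finitely presented \cite{Mih85} and, more generally, when the extension has bounded depth \cite{Mih17}. Mihalik also treated virtually metabelian groups, and solvable groups whose last non-trivial derived subgroup contains an element of infinite order (see \cite{Mih86,Mih87} and the account in \cite{Mih25}). To our knowledge, his question of whether all finitely presented solvable groups are semistable has remained open. We answer it for the larger class of elementary amenable groups.

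\begin{thmx}\label{thm:A}
Every finitely presented elementary amenable group is semistable at infinity. In particular, every finitely presented virtually solvable group is semistable at infinity.
\end{thmx}

Elementary amenability is only needed for a quotient of the group, and the homological consequence does not require a finite presentation.

\begin{thmx}\label{thm:B}
Let $G$ be a group of type $\FP_2$ with no non-Abelian free subgroups. Suppose that $G$ has an elementary amenable quotient that is not virtually cyclic. Then $\H^2(G;\Z[G])$ is free Abelian. If $G$ is finitely presented, then it is semistable at infinity.
\end{thmx}

\begin{corx}\label{cor:C}
If $G$ is an elementary amenable group of type $\FP_2$, then $\H^2(G;\Z[G])$ is free Abelian.
\end{corx}

One case of the homological statement uses the method of Fisher \cite{Fis25}. Given an epimorphism $\chi\colon G\to\Z$, he studies a short exact sequence, which he attributes to Jaikin-Zapirain, in which a module coinduced from $\ker\chi$ appears as a quotient of the sum of two Novikov modules, one for $\chi$ and one for $-\chi$. Vanishing of Novikov (co)homology in both directions then gives information about coinduced coefficients, which he uses to study the cohomological dimension and finiteness properties of $\ker\chi$. If we instead feed in a module coinduced from the trivial group, the same sequence computes locally finite homology, and it yields the homological form of Theorem~\ref{thm:Mihalik} for algebraic fibrations (Proposition~\ref{prop:fibred}). Together with results of Bieri--Neumann--Strebel \cite{BNS87}, this handles groups of virtual first Betti number at least two.

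The difficulty lies in the remaining case. As Fisher points out, his method needs $\chi$ and $-\chi$ at the same time, whereas a properly ascending HNN extension has vanishing first Novikov homology in only one of the two directions. Here we regard $\pm\chi$ as the two points at infinity of a line on which $G$ acts, and then change the space. The following theorem plays the role of two-sided Novikov vanishing for an arbitrary proper $\mathrm{CAT}(0)$ space. A subset of $G$ is called \emph{connected} if it spans a connected subgraph of the Cayley graph.

\begin{thmx}\label{thm:D}
Let $G$ be a group of type $\FP_2$, with a fixed finite generating set, acting by isometries on a proper $\mathrm{CAT}(0)$ space $\Omega$, and let $o\in\Omega$. Suppose that the set $\{g\in G : go\notin\mathcal B\}$ is non-empty and connected for every closed ball and every closed horoball $\mathcal B\subseteq\Omega$. Then $\H^2(G;\Z[G])$ is free Abelian. If $G$ is finitely presented, then it is semistable at infinity.
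\end{thmx}

The action is not assumed to be proper, discrete, or cocompact. As with a Novikov ring, the proof comes down to summing a geometric series $1+\Phi+\Phi^2+\cdots$, where now $\Phi$ pushes chains away from $o$. Pushes of this kind are familiar from the work of Bestvina--Mess \cite{BM91} and Bieri--Geoghegan \cite{BG03}. Note that the latter authors study the connectivity of horoballs, while we need that of their complements.

We apply Theorem~\ref{thm:D} to an action on $\HH^3$ that fixes the point $\infty$ of the boundary $\C\cup\{\infty\}$. The point $\infty$ corresponds to the good direction $\chi$, while the bad direction $-\chi$ is replaced by the whole plane $\C$. The main new observation is that, in the absence of free subgroups, \emph{every} point of this plane is a good direction (Proposition~\ref{prop:box}). The argument is a variation on the one by which Bieri and Strebel \cite{BS80} show that one of two opposite half-spaces is connected. In hyperbolic space there is room for many disjoint translates of a half-space, and this removes the alternative.

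\begin{thmx}\label{thm:E}
Let $G$ be a group of type $\FP_2$ with no non-Abelian free subgroups. Suppose that $G$ is the ascending HNN extension of a finitely generated group $B$ along an injective endomorphism $\psi$, and that $\psi$ has an eigenvalue of modulus greater than one on $\Hom(B,\C)$. Then $\H^2(G;\Z[G])$ is free Abelian. If $G$ is finitely presented, then it is semistable at infinity.
\end{thmx}

Nothing is assumed here about the relations of $B$ or about the depth of the extension.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} collects the criteria we use for semistability and for freeness of $\H^2(G;\Z[G])$. Section~\ref{sec:fibred} applies Fisher's exact sequence to groups that algebraically fibre. We prove Theorem~\ref{thm:D} in Section~\ref{sec:push} and Theorem~\ref{thm:E} in Section~\ref{sec:HNN}. In Section~\ref{sec:EA} we deduce Theorems~\ref{thm:A} and~\ref{thm:B} and Corollary~\ref{cor:C}. Section~\ref{sec:limits} compares fibring with semistability and describes what the method leaves open.

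\section{Preliminaries on Cayley complexes}\label{sec:prelim}

\begin{conv}
Let $G$ be a group of type $\FP_2$ with a finite generating set $S$ and word metric $d$. The Cayley graph has an edge from $g$ to $gs$ for all $g\in G$ and $s\in S$, and $G$ acts on the left. We denote by $X$ a $2$-complex with $\H_1(X;\Z)=0$ obtained from the Cayley graph by attaching finitely many free $G$-orbits of $2$-cells. If $G$ is finitely presented, we take $X$ to be simply connected. The subcomplex \emph{spanned} by $U\subseteq G$ consists of the cells all of whose vertices lie in $U$. For $K\subseteq G$, we write $X-K$ for the subcomplex spanned by $G\smallsetminus K$.
\end{conv}

A finitely presented group is semistable at infinity if and only if, for every proper edge ray $r$, the inverse system of groups $\pi_1(X-K,r)$ satisfies the Mittag-Leffler condition as $K$ ranges over the finite subsets of $G$ \cite[Chapter 16]{Geo08}. This does not depend on the choice of $X$. Both semistability and the Abelian group $\H^2(G;\Z[G])$ are unchanged on passing to a subgroup of finite index.

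\begin{lem}\label{lem:criterion}
Let $G$ be finitely presented. Suppose that for every finite $K\subseteq G$ there is a finite $L\supseteq K$ with the following property: for every finite $L'\supseteq L$ there is a finite $L''\supseteq L'$ such that every edge path in $X-L$ with endpoints outside $L''$ is homotopic in $X-K$, relative to its endpoints, to an edge path in $X-L'$. Then $G$ is semistable at infinity.
\end{lem}
\begin{proof}
Let $r$ be a proper edge ray, and choose integers $a\leqslant b$ such that $r|_{[a,\infty)}$ misses $L$ and $r|_{[b,\infty)}$ misses $L''$. Conjugating a loop in $X-L$ based at $r(a)$ by $r|_{[a,b]}$ gives a path to which the hypothesis applies. Hence $\pi_1(X-L,r)$ and $\pi_1(X-L',r)$ have the same image in $\pi_1(X-K,r)$ for every $L'\supseteq L$. This is the Mittag-Leffler condition.
\end{proof}

For an Abelian group $A$, let $A^G$ be the coinduced module of all functions $G\to A$. The complex $A^G\otimes_{\Z[G]}C_\bullet(X)$ consists of the cellular chains of $X$ with coefficients in $A$ and arbitrary support. Since $\H_1(X;\Z)=0$, its first homology is $\H_1(G;A^G)$. The next lemma is a form of an observation in \cite{GM85}.

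\begin{lem}\label{lem:free}
Let $G$ be of type $\FP_2$. If $\H_1(G;A^G)=0$ for every Abelian group $A$, then $\H^2(G;\Z[G])$ is free Abelian.
\end{lem}
\begin{proof}
The finitely supported cochains $C_c^\bullet(X)$ form a complex of free Abelian groups, and $\Hom_\Z(C_c^\bullet(X),A)\cong A^G\otimes_{\Z[G]}C_\bullet(X)$. By the universal coefficient theorem, $\Ext_\Z^1(\H_c^2(X),A)$ embeds in $\H_1(G;A^G)=0$. As $A$ is arbitrary, $\H^2_c(X)$ is free Abelian. Extending $C_\bullet(X)$ to a free resolution of $\Z$ exhibits $\H^2(G;\Z[G])$ as a subgroup of $\H^2_c(X)$.
\end{proof}

\begin{lem}\label{lem:tree}
Suppose that $X=Y\cup Y'$ is a union of two subcomplexes. Let $T$ be the graph with a vertex for each component of $Y$, a vertex for each component of $Y'$, and an edge for each component of $Y\cap Y'$, with incidence given by inclusion. Then $T$ is a tree.
\end{lem}
\begin{proof}
As $X$ is connected and $\H_1(X;\Z)=0$, the Mayer--Vietoris sequence gives an exact sequence
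\[
0\longrightarrow \H_0(Y\cap Y')\longrightarrow \H_0(Y)\oplus\H_0(Y')\longrightarrow\Z\longrightarrow0.
\]
This is the augmented cellular chain complex of $T$.
\end{proof}

\section{Novikov homology and algebraic fibrations}\label{sec:fibred}

Let $\chi\colon G\to\Z$ be an epimorphism with kernel $N$, and let $t\in G$ satisfy $\chi(t)=1$. For a right $\Z[N]$-module $M$, there is a short exact sequence of right $\Z[G]$-modules
\begin{equation}\label{eq:SES}
0\longrightarrow M[t\inv,t]\longrightarrow M\llbracket t\inv,t]\oplus M[t\inv,t\rrbracket\longrightarrow M\llbracket t\inv,t\rrbracket\longrightarrow0
\end{equation}
by \cite[Observation 3.2]{Fis25}. Its terms consist of the series $\sum m_it^i$ whose supports are finite, bounded above or below, and arbitrary, respectively, with the action twisted by conjugation by $t$. The outer terms are the modules induced and coinduced from $M$. The two summands in the middle are modules over the Novikov rings $\widehat{\Z[G]}^{-\chi}$ and $\widehat{\Z[G]}^{\chi}$.

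\begin{prop}\label{prop:fibred}
Let $G$ be of type $\FP_2$, and let $\chi\colon G\to\Z$ be an epimorphism whose kernel $N$ is infinite and finitely generated. Then $\H^2(G;\Z[G])$ is free Abelian.
\end{prop}
\begin{proof}
Let $A$ be an Abelian group and take $M=A^N$ in \eqref{eq:SES}, so that the right-hand term is $A^G$. The long exact sequence and Shapiro's Lemma give an exact sequence
\[
\H_1(G;M\llbracket t\inv,t])\oplus\H_1(G;M[t\inv,t\rrbracket)\longrightarrow\H_1(G;A^G)\longrightarrow\H_0(N;A^N).
\]
Since $N$ is finitely generated, Sikorav's Theorem \cite[Proposition 3.8]{Fis25} gives $\H_i(G;\widehat{\Z[G]}^{\pm\chi})=0$ for $i\leqslant1$. The same vanishing then holds for all modules over these rings \cite[Lemma 2.6]{Fis25}, so the left-hand term is zero.

The right-hand term is the zeroth homology, with arbitrary supports, of a Cayley graph of $N$. This graph is infinite, connected, and locally finite, so we can choose a proper ray from each vertex in such a way that each edge is crossed only finitely many times in total. Summing along these rays shows that every $0$-chain is a boundary. Thus $\H_1(G;A^G)=0$, and Lemma~\ref{lem:free} applies.
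\end{proof}

Recall that a non-zero character $\chi\colon G\to\R$ of a finitely generated group lies in the invariant $\Sigma(G)$ if $\{g:\chi(g)\geqslant c\}$ is connected for some, equivalently every, $c\in\R$. The set $\Sigma(G)$ is open, and a character with infinite cyclic image has finitely generated kernel if and only if $\pm\chi\in\Sigma(G)$ \cite{BNS87}. For finitely presented groups, the next result is due to Bieri, Neumann, and Strebel \cite{BNS87}. We include their argument, which goes back to \cite{BS80}, to make clear that type $\FP_2$ suffices.

\begin{prop}\label{prop:BNS}
Let $G$ be a group of type $\FP_2$ with no non-Abelian free subgroups, and let $\pi\colon G\to\Z^2$ be an epimorphism. Then there is an epimorphism $G\to\Z$ whose kernel is infinite and finitely generated.
\end{prop}
\begin{proof}
Let $P=\ker\pi$, and assume that $S$ contains elements mapping to the standard basis of $\Z^2$. Let $\chi$ be a non-zero character factoring through $\pi$. For $w>0$, let $Y_+$, $Y_-$, and $Y_0$ be the subcomplexes spanned by the sets $\{\chi\geqslant-w\}$, $\{\chi\leqslant w\}$, and $\{|\chi|\leqslant w\}$. If $w$ is large, then $X=Y_+\cup Y_-$. Moreover, each of the three subcomplexes has connected image in $P\backslash X$, because half-planes and wide strips are connected in the standard grid. Let $P_+$, $P_-$, and $P_0$ be the stabilisers in $P$ of the components containing $1$. By Lemma~\ref{lem:tree}, $P=P_+*_{P_0}P_-$.

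Since $P$ has no non-Abelian free subgroups, either $P$ equals $P_+$ or $P_-$, or $P_0$ has index two in both. In the last case $P$ is generated by $P_0$ and two further elements, so after increasing $w$ we have $P=P_0$. In every case, one of $Y_+$ and $Y_-$ is connected for some $w$. Hence $\chi\in\Sigma(G)\cup-\Sigma(G)$.

The non-zero characters factoring through $\pi$ form a punctured plane. It is connected and is covered by the open sets $\Sigma(G)$ and $-\Sigma(G)$, which are exchanged by $\chi\mapsto-\chi$. These sets therefore meet in a non-empty open subset of the plane, and this subset contains a character with image $\Z$. Its kernel is finitely generated, and it is infinite because its image under $\pi$ is infinite.
\end{proof}

\section{Pushing to infinity}\label{sec:push}

\begin{defn}[Push]
Let $F\colon G\to[0,\infty)$ be Lipschitz for the word metric. A \emph{push} for $F$ consists of a constant $m$, a vertex $\Phi(g)$ for each $g\in G$, and an edge path $\Phi(e)$ for each edge $e$ of $X$, such that
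\begin{enumerate}
\item $d(g,\Phi(g))\leqslant m$ and $F(\Phi(g))\geqslant F(g)+1$;
\item if $e$ runs from $g$ to $g'$, then $\Phi(e)$ runs from $\Phi(g)$ to $\Phi(g')$, has length at most $m$, and all of its vertices $v$ satisfy $F(v)\geqslant\min\{F(g),F(g')\}+1$.
\end{enumerate}
\end{defn}

A push is not required to be equivariant. We extend it to edge paths by reversal and concatenation, so that it can be iterated.

\begin{prop}\label{prop:push}
Let $G$ be of type $\FP_2$, and suppose that some Lipschitz function $F\colon G\to[0,\infty)$ admits a push. Then $\H^2(G;\Z[G])$ is free Abelian. If $G$ is finitely presented, then it is semistable at infinity.
\end{prop}
\begin{proof}
Let $\kappa$ be a Lipschitz constant for $F$. For each $g\in G$, choose a path $p_g$ of length at most $m$ from $g$ to $\Phi(g)$. For an edge $e$ from $g$ to $g'$, the loop
\[
\omega_e=e\cdot p_{g'}\cdot\Phi(e)\inv\cdot p_g\inv
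\]
has length at most $3m+1$. There are only finitely many $G$-orbits of loops of this length. Hence there is a constant $\rho\geqslant m$ such that every $\omega_e$ bounds a $2$-chain $D(e)$ in the subcomplex spanned by the ball of radius $\rho$ about $g$. If $G$ is finitely presented, we may also assume that $\omega_e$ is null-homotopic in this subcomplex.

The maps $\Phi$ and $D$ move supports by a bounded amount, so they extend to chains with arbitrary support and with coefficients in any Abelian group $A$. Let $\zeta$ be a $1$-cycle of this kind. Then $\Phi\zeta$ is a cycle, and the paths $p_g$ cancel in $\partial D\zeta$, so that $\partial D\zeta=\zeta-\Phi\zeta$. Since $F\geqslant0$, the chain $D\Phi^k\zeta$ is supported on cells whose vertices satisfy $F\geqslant k-\kappa\rho$. Each cell therefore occurs in only finitely many terms of the series
\[
D(1+\Phi+\Phi^2+\cdots)\zeta,
\]
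and the series defines a $2$-chain with boundary $\zeta$. Thus $\H_1(G;A^G)=0$, and the first claim follows from Lemma~\ref{lem:free}.

\smallskip

Now let $G$ be finitely presented. We verify the hypothesis of Lemma~\ref{lem:criterion}. Let $\gamma$ be an edge path from $a$ to $b$ and put $\gamma_k=\Phi^k(\gamma)$. Then:
\begin{itemize}
\item $\gamma_k$ lies in the $2mk$-neighbourhood of $\gamma$;
\item $F\geqslant k$ on the vertices of $\gamma_k$;
\item $\gamma_k$ is homotopic to $p_{\Phi^k(a)}\cdot\gamma_{k+1}\cdot p_{\Phi^k(b)}\inv$, relative to its endpoints, in the subcomplex spanned by the $\rho$-neighbourhood of $\gamma_k$.
\end{itemize}
Given a finite set $K$, choose an integer $k_0>\max_KF+\kappa\rho$, and let $L$ be the $(2mk_0+\rho)$-neighbourhood of $K$. Suppose that $\gamma$ misses $L$. Then the $\rho$-neighbourhood of $\gamma_k$ misses $K$ for every $k$. For $k<k_0$ this follows from the first property, and for $k\geqslant k_0$ from the second.

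Given a finite set $L'\supseteq L$, choose an integer $k>\max_{L'}F$, and let $L''$ be the $mk$-neighbourhood of $L'$. By the third property, $\gamma$ is homotopic in $X-K$ to $q_a\cdot\gamma_k\cdot q_b\inv$, where $q_a$ and $q_b$ are paths of length at most $mk$ starting at $a$ and $b$. The path $\gamma_k$ misses $L'$ by the choice of $k$. If $a,b\notin L''$, then so do $q_a$ and $q_b$.
\end{proof}

Let $\Omega$ be a proper $\mathrm{CAT}(0)$ space with base point $o$, and let $\overline\Omega=\Omega\cup\partial\Omega$ be its visual compactification. For $p\in\Omega$ put
\[
b_p(x)=d_\Omega(p,x)-d_\Omega(p,o),
\]
and for $p\in\partial\Omega$ let $b_p$ be the Busemann function at $p$ that vanishes at $o$. For each $x\in\Omega$, the function $p\mapsto b_p(x)$ is continuous on the compact space $\overline\Omega$ \cite[Chapter II.8]{BH99}. The non-empty sublevel sets of the functions $b_p$ are the closed balls and horoballs.

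\begin{proof}[Proof (of Theorem~\ref{thm:D})]
By hypothesis, the set
\[
G_{p,c}=\{g\in G: b_p(go)>c\}
\]
is non-empty and connected for all $p\in\overline\Omega$ and $c\in\R$. Put $F(g)=d_\Omega(o,go)$. This function is Lipschitz with constant $\kappa=\max_{s\in S}F(s)$, and
\begin{equation}\label{eq:F}
F(gw)-F(g)=b_{g\inv o}(wo)\qquad\text{for all }g,w\in G.
\end{equation}
By Proposition~\ref{prop:push}, it suffices to construct a push for $F$.

The open sets $\{p:b_p(wo)>\kappa+2\}$, for $w\in G$, cover $\overline\Omega$. By compactness, finitely many of them do, say those with $w$ in a finite set $W$. By \eqref{eq:F}, for each $g\in G$ we can choose $w_g\in W$ such that $\Phi(g):=gw_g$ satisfies
\[
F(\Phi(g))\geqslant F(g)+\kappa+2.
\]

Next, fix $u\in W$ and $u'\in SW$, and consider the compact set
\[
\Lambda(u,u')=\{p\in\overline\Omega: b_p(uo)\geqslant2\text{ and }b_p(u'o)\geqslant2\}.
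\]
For each $p$ in this set there is an edge path from $u$ to $u'$ with vertices in $G_{p,1}$. The same path works for all points near $p$, so finitely many paths suffice for the whole of $\Lambda(u,u')$. There are finitely many pairs $(u,u')$. Hence all of these paths, and all elements of $W$, have length at most some constant $m$.

Let $e$ be the edge from $g$ to $gs$, and put $p=g\inv o$, $u=w_g$, and $u'=sw_{gs}$. We have $F(gu)\geqslant F(g)+2$ and
\[
F(gu')=F(\Phi(gs))\geqslant F(gs)+\kappa+2\geqslant F(g)+2,
\]
so $p\in\Lambda(u,u')$ by \eqref{eq:F}. Choose a path of length at most $m$ from $u$ to $u'$ in $G_{p,1}$, and let $\Phi(e)$ be its translate by $g$. It runs from $\Phi(g)$ to $\Phi(gs)$, and $F>F(g)+1$ on its vertices by \eqref{eq:F}. Thus $\Phi$ is a push.
\end{proof}

\section{Ascending HNN extensions and hyperbolic space}\label{sec:HNN}

Throughout this section, $G$ satisfies the hypotheses of Theorem~\ref{thm:E}.

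\begin{notation}\label{not:HNN}
Write $G=\langle B,t\mid t\inv bt=\psi(b)\text{ for }b\in B\rangle$. Let $\chi\colon G\to\Z$ be the epimorphism with $\chi(B)=0$ and $\chi(t)=1$. Its kernel is the ascending union $N=\bigcup_{k\geqslant0}t^kBt^{-k}$. We use the generating set $S=S_B\cup\{t\}$, where $S_B$ is a finite generating set of $B$.

Fix a non-zero homomorphism $\lambda\colon B\to\C$ and a number $\mu\in\C$ such that $\lambda\circ\psi=\mu\lambda$ and $|\mu|>1$. Fix also $s_0\in S_B$ with $\lambda(s_0)\neq0$. The formula $\lambda(t^kbt^{-k})=\mu^{-k}\lambda(b)$ extends $\lambda$ to a homomorphism $N\to\C$, and $\lambda(tnt\inv)=\mu\inv\lambda(n)$ for all $n\in N$. Hence $G$ acts by isometries on the upper half-space $\HH^3=\C\times\R_{>0}$ via
\[
nt^h\cdot(z,y)=(\mu^{-h}z+\lambda(n),\ |\mu|^{-h}y),\qquad n\in N,\ h\in\Z.
\]
Let $P$ be the kernel of this action. Let $o=(0,1)$ and write $go=(z(g),y(g))$.
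\end{notation}

We have $y(g)=|\mu|^{-\chi(g)}$. Two elements $g$ and $g'$ lie in the same coset of $P$ if and only if $go=g'o$. The coordinates change along edges as follows, where $b\in B$:
\begin{equation}\label{eq:steps}
\begin{aligned}
z(gt)&=z(g), & y(gt)&=y(g)/|\mu|,\\
z(gb)&=z(g)+\mu^{-\chi(g)}\lambda(b),\qquad & y(gb)&=y(g).
\end{aligned}
\end{equation}
For $\xi\in\C$ and $r>0$, define the \emph{box}
\[
Q(\xi,r)=\{g\in G: |z(g)-\xi|\leqslant r\text{ and }y(g)\leqslant r\}.
\]
Boxes are invariant under left multiplication by $P$, and $nQ(\xi,r)=Q(\xi+\lambda(n),r)$ for $n\in N$.

\begin{lem}\label{lem:transitive}
Let $O$ be the complement in $G$ of a finite union of boxes $Q(\xi_i,r)$. Then $P$ acts transitively on the components of the subcomplex spanned by $O$.
\end{lem}
\begin{proof}
Let $u,u'\in O$, and let $\gamma$ be any edge path from $u$ to $u'$. Choose an integer $h\leqslant\min\{\chi(u),\chi(u')\}$ with $|\mu|^{-h}>r$. For $k\geqslant1$, the element $a=t^hs_0^kt^{-h}$ acts on $\HH^3$ as the horizontal translation by $k\mu^{-h}\lambda(s_0)$. Take $k$ so large that $|z(v)-\xi_i|>r$ for every vertex $v$ of $a\gamma$ and every $i$. Then $au$ and $au'$ are joined in $O$.

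Consider the path that starts at $u$ and reads the word
\[
t^{h-\chi(u)}\,s_0^k\,t^{\chi(u)-h}.
\]
We use \eqref{eq:steps} to see that it stays in $O$. Along the first part, $z$ is constant and $y$ increases, so the path cannot enter a box. Along the second part, $y>r$. Along the third part, $z=z(au)$. The endpoint of the path has the same coordinates as $au$, and so it lies in $Pau$. Thus the components of $u$ and $au$ lie in the same $P$-orbit. The same argument applies to $u'$ and $au'$.
\end{proof}

The next proposition is the only place in this section where we use that $G$ is of type $\FP_2$ and has no non-Abelian free subgroups.

\begin{prop}\label{prop:box}
The complement in $G$ of every box is connected.
\end{prop}
\begin{proof}
Suppose that the complement of $Q=Q(\xi,r)$ is disconnected. We will find a non-Abelian free subgroup of $P$.

Let $\ell\geqslant1$ bound the lengths of the boundaries of the $2$-cells of $X$. By \eqref{eq:steps}, if $g$ lies in a box $Q(\xi',r)$ and $d(g,g')\leqslant2\ell$, then
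\[
|z(g')-\xi'|\leqslant r+2\ell\,|\mu|^{2\ell}\,r\max_{s\in S_B}|\lambda(s)|.
\]
Hence, for $k$ large, the four boxes $Q_i=s_0^{ik}Q$ with $1\leqslant i\leqslant4$ are pairwise at distance greater than $2\ell$. Each of them has disconnected complement.

Let $O=G\smallsetminus(Q_1\cup\dots\cup Q_4)$, and let $Y_0$ be the subcomplex spanned by $O$. For $1\leqslant i\leqslant4$, let $Y_i$ be the union of the closed cells having a vertex in $Q_i$. The subcomplexes $Y_1,\dots,Y_4$ are pairwise disjoint, and together with $Y_0$ they cover $X$. Let $T$ be the tree given by Lemma~\ref{lem:tree} for $Y=Y_0$ and $Y'=Y_1\cup\dots\cup Y_4$. A vertex of $T$ has \emph{type} $i$ if it is a component of $Y_i$. The group $P$ acts on $T$ preserving types, and it is transitive on the vertices of type $0$ by Lemma~\ref{lem:transitive}.

We claim that, for each $1\leqslant i\leqslant4$, some vertex of type $i$ is adjacent to two distinct vertices of type $0$. Suppose not, and take any edge path with endpoints outside $Q_i$. Consider a maximal subpath with vertices in $Q_i$, and extend it by one edge at each end. The extended subpath lies in a single component of $Y_i$. Its endpoints are adjacent to $Q_i$ but not in it, so they lie in $O$. By assumption they lie in the same component of $Y_0$, and we may replace the subpath by a path in $Y_0$. Doing so for every such subpath shows that the complement of $Q_i$ is connected. This contradiction proves the claim.

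Fix a vertex $v$ of type $0$. By the claim and transitivity, for each $1\leqslant i\leqslant4$ there is an element $g_i\in P$ such that $g_iv$ is at distance two from $v$ and the midpoint of the segment $[v,g_iv]$ has type $i$. The same is then true of $g_i\inv$. Let $a_1\cdots a_n$ be a non-empty word in the letters $g_i^{\pm1}$ in which consecutive letters have different indices. Concatenate the segments between consecutive terms of the sequence
\[
v,\quad a_1v,\quad a_1a_2v,\quad\dots,\quad a_1\cdots a_nv.
\]
Consecutive segments have midpoints of different types, so the resulting path does not backtrack. Hence $a_1\cdots a_nv\neq v$. Every non-empty reduced word in $g_1g_2$ and $g_3g_4$ expands to a word of this form. These two elements therefore generate a free group of rank two, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:E})]
We apply Theorem~\ref{thm:D} to the action of Notation~\ref{not:HNN}. Let $\mathcal B\subseteq\HH^3$ be a closed ball or horoball, and let $U=\{g\in G:go\notin\mathcal B\}$. We must show that $U$ is non-empty and connected.

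Suppose first that $\mathcal B$ is a horoball centred at $\infty$. Then $U=\{g:\chi(g)\geqslant h\}$ for some $h\in\Z$, and this set is non-empty. If $g,g'\in U$, then $g\inv g'=t^ibt^{-j}$ for some $i,j\geqslant0$ and $b\in B$. Writing $b$ as a word in $S_B$ gives a path from $g$ to $g'$ along which $\chi\geqslant\min\{\chi(g),\chi(g')\}$. Hence $U$ is connected.

In all other cases, $\mathcal B$ is the intersection of $\HH^3$ with a closed Euclidean ball. Let $\xi\in\C$ be the point vertically below its Euclidean centre. For $r$ large, $U$ contains the complement of $Q(\xi,r)$, which is non-empty, and is connected by Proposition~\ref{prop:box}. It remains to join each $g\in U$ to this complement inside $U$. Choose $\varepsilon\in\{\pm1\}$ such that
\[
\operatorname{Re}\left(\overline{(z(g)-\xi)}\cdot\varepsilon\mu^{-\chi(g)}\lambda(s_0)\right)\geqslant0.
\]
By \eqref{eq:steps}, along the ray $g,gs_0^{\varepsilon},gs_0^{2\varepsilon},\dots$ the coordinate $y$ is constant, while $|z-\xi|$ increases to infinity. Every non-empty horizontal slice of $\mathcal B$ is a disc centred at $\xi$. The ray therefore stays in $U$, and it eventually leaves $Q(\xi,r)$.
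\end{proof}

\section{An application to elementary amenable groups}\label{sec:EA}

We first combine the two cases treated so far.

\begin{thm}\label{thm:dichotomy}
Let $G$ be a group of type $\FP_2$ with no non-Abelian free subgroups, and suppose that $G$ is the ascending HNN extension of a finitely generated group $B$ along $\psi$. Suppose that there is a finite-index subgroup $B_1\leqslant B$ such that $\psi(B_1)\leqslant B_1$ and $\psi$ does not act nilpotently on $\Hom(B_1,\Z)$. Then $\H^2(G;\Z[G])$ is free Abelian. If $G$ is finitely presented, then it is semistable at infinity.
\end{thm}
\begin{proof}
Let $t$ be the stable letter, and put
\[
N=\bigcup_{k\geqslant0}t^kBt^{-k},\qquad N_1=\bigcup_{k\geqslant0}t^kB_1t^{-k}.
\]
Both unions are ascending, so $|N:N_1|\leqslant|B:B_1|$. Hence $N_1\rtimes\langle t\rangle$ has finite index in $G$, and it is the ascending HNN extension of $B_1$ along $\psi$. We may thus assume that $B_1=B$.

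If $\psi$ has an eigenvalue of modulus greater than one on $\Hom(B,\C)$, then Theorem~\ref{thm:E} applies. Otherwise, since $\psi$ acts on $\Hom(B,\Z)$ by a non-nilpotent integer matrix, it has a non-zero eigenvalue which is an algebraic integer all of whose conjugates lie in the closed unit disc. By Kronecker's theorem, this eigenvalue is a root of unity. Hence there are $m\geqslant1$ and a non-zero homomorphism $\lambda\colon B\to\Z$ with $\lambda\circ\psi^m=\lambda$.

The formula $\lambda(t^{mk}bt^{-mk})=\lambda(b)$ extends $\lambda$ to a homomorphism $N\to\Z$ that is invariant under conjugation by $t^m$. The finite-index subgroup $N\rtimes\langle t^m\rangle$ therefore maps onto $\Z^2$. By Proposition~\ref{prop:BNS}, it maps onto $\Z$ with infinite, finitely generated kernel. We conclude by Proposition~\ref{prop:fibred} and Theorem~\ref{thm:Mihalik}.
\end{proof}

To produce the subgroup $B_1$, we use the standard stratification of elementary amenable groups. Let $\mathcal X_0$ consist of the trivial group. A group lies in $\mathcal X_{\beta+1}$ if it has a normal subgroup $K$ such that the quotient is finitely generated and virtually Abelian, and every finitely generated subgroup of $K$ lies in $\mathcal X_\beta$. For a limit ordinal $\alpha$, put $\mathcal X_\alpha=\bigcup_{\beta<\alpha}\mathcal X_\beta$. Every elementary amenable group lies in $\mathcal X_\alpha$ for some ordinal $\alpha$ \cite[Lemma 3.1]{KLM88}.

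\begin{lem}\label{lem:EA}
Let $H$ be an infinite, finitely generated, elementary amenable group, and let $\psi$ be an injective endomorphism of $H$. Then there is a finite-index subgroup $H_1\leqslant H$ such that $\psi(H_1)\leqslant H_1$ and $\psi$ does not act nilpotently on $\Hom(H_1,\Z)$. In particular, $H_1$ maps onto $\Z$.
\end{lem}
\begin{proof}
Let $\alpha$ be the least ordinal such that some finite-index subgroup $H_0\leqslant H$ lies in $\mathcal X_\alpha$. It is not zero, since $H$ is infinite, and by minimality it is not a limit. Write $\alpha=\beta+1$, and let $K\trianglelefteq H_0$ be as in the definition of $\mathcal X_{\beta+1}$. Let $H_0'\leqslant H_0$ be the preimage of a free Abelian subgroup of finite index in $H_0/K$.

Let $H_1$ be the intersection of all subgroups of $H$ of index at most $|H:H_0'|$. It has finite index because $H$ is finitely generated. Taking preimages under $\psi$ does not increase the index of a subgroup, so $\psi(H_1)\leqslant H_1$.

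Suppose that $\psi^k$ acts as zero on $\Hom(H_1,\Z)$ for some $k$. Then the map from $H_1$ to the free Abelian group $H_0'/K$ vanishes on $\psi^k(H_1)$. Hence $\psi^k(H_1)$ is a finitely generated subgroup of $K$, and so it lies in $\mathcal X_\beta$. But $\psi^k(H_1)\cong H_1$, which contradicts the minimality of $\alpha$.
\end{proof}

The last ingredient is the splitting theorem of Bieri and Strebel.

\begin{thm}[{\cite[Theorem A]{BS78}}]\label{thm:BS}
Let $G$ be of type $\FP_2$, let $\chi\colon G\to\Z$ be an epimorphism, and let $t\in G$ satisfy $\chi(t)=1$. Then $G$ is an HNN extension with stable letter $t$ whose base and associated subgroups are finitely generated subgroups of $\ker\chi$.
\end{thm}

\begin{proof}[Proof (of Theorem~\ref{thm:B})]
Let $\pi\colon G\to E$ be an epimorphism onto an elementary amenable group that is not virtually cyclic. Apply Lemma~\ref{lem:EA} to the identity map of $E$. After passing to finite-index subgroups of $E$ and $G$, we may assume that $E$ maps onto $\Z$. Let $\chi\colon G\to\Z$ be the composite epimorphism, and let $B$ and $t$ be the base and stable letter given by Theorem~\ref{thm:BS}. An HNN extension in which both associated subgroups are proper contains a non-Abelian free subgroup. Hence, after possibly replacing $t$ by $t\inv$, the group $G$ is the ascending HNN extension of $B$ along $\psi(b)=t\inv bt$.

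Let $H=\pi(B)$. This is a finitely generated elementary amenable group, and conjugation by $\pi(t)$ induces an injective endomorphism $\overline\psi$ of $H$ with $\pi\circ\psi=\overline\psi\circ\pi$. If $H$ were finite, then $\pi(t)$ would normalise it, and $E=H\langle\pi(t)\rangle$ would be virtually cyclic. So $H$ is infinite.

Let $H_1\leqslant H$ be given by Lemma~\ref{lem:EA}, and let $B_1$ be its preimage in $B$. Then $B_1$ has finite index in $B$ and $\psi(B_1)\leqslant B_1$. The group $\Hom(H_1,\Z)$ embeds equivariantly in $\Hom(B_1,\Z)$, so $\psi$ does not act nilpotently on the latter. The result follows from Theorem~\ref{thm:dichotomy}.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:A} and Corollary~\ref{cor:C})]
A virtually cyclic group $G$ is semistable at infinity and has $\H^2(G;\Z[G])=0$. Any other elementary amenable group of type $\FP_2$ satisfies the hypotheses of Theorem~\ref{thm:B}, since it is amenable and is a quotient of itself.
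\end{proof}

\section{Fibring versus semistability}\label{sec:limits}

The simplest example already shows why the line has to be replaced by hyperbolic space.

\begin{ex}
Let $G=\langle a,t\mid t\inv at=a^2\rangle$. Every finite-index subgroup of $G$ has first Betti number one, and the kernel of its epimorphism to $\Z$ is isomorphic to $\Z[\frac12]$. By Sikorav's Theorem, no character of a finite-index subgroup has vanishing first Novikov homology in both directions, so the argument of Proposition~\ref{prop:fibred} never applies. On the other hand, Notation~\ref{not:HNN} with $\lambda(a)=1$ and $\mu=2$ gives the usual action of $G$ on the hyperbolic plane inside $\HH^3$, and this action satisfies the hypothesis of Theorem~\ref{thm:D}. The horoball at $\infty$ is the one whose connectivity fails in $G$, but Theorem~\ref{thm:D} only asks about its complement.
\end{ex}

We do not prove that all finitely presented ascending HNN extensions are semistable, even among groups without free subgroups. Theorem~\ref{thm:dichotomy} says nothing when $\psi$ acts nilpotently on $\Hom(B_1,\Z)$ for every $\psi$-invariant subgroup $B_1$ of finite index. Lemma~\ref{lem:EA} excludes this for elementary amenable groups, but its proof has no analogue for general amenable groups.

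\begin{q}
Is every finitely presented amenable group with infinite Abelianisation semistable at infinity?
\end{q}

\end{document}
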